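\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\oo{\mathcal O}
\newcommand\A{\mathcal A}
\newcommand\E{\mathcal E}
\newcommand\F{\mathcal F}
\newcommand\K{\mathcal K}
\newcommand\X{\mathcal X}
\newcommand\cH{\mathcal H}
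\newcommand\sEnd{\mathcal{E}nd}
\newcommand\sHom{\mathcal{H}om}
\newcommand\pD{{}^p\!D}
\newcommand\pH{{}^p\!H}
\newcommand\db{\bar\partial}
\newcommand\HK{hyper-K\"ahler}

\begin{document}
\title{Autoequivalences of twisted hyper-K\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a very general \HK{} fourfold of $K3^{[2]}$-type, twisted by the Brauer class of one of Markman's hyperholomorphic kernels, and classify all Fourier--Mukai equivalences with values in its derived category. There are exactly two Fourier--Mukai partners, and every Fourier--Mukai autoequivalence is a shift. The proof combines a form of Mukai's lemma for Calabi--Yau categories of dimension four with the ergodicity of the monodromy action.
\end{abstract}
\subjclass{14J42, 14F08}
\keywords{\HK{} fourfolds, derived categories, autoequivalences, Fourier--Mukai partners}
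\maketitle

\section{Introduction}

Once the Fourier--Mukai partners of a manifold are known, one wants to know the equivalences themselves. The hard part is to control those which act trivially on cohomology. For K3 surfaces this was first achieved by Huybrechts, Macr\`i and Stellari \cite{HMS}, for generic twisted and generic non-projective surfaces. Bayer and Bridgeland \cite{BB} later treated Picard rank one. Both works depend on a lemma of Mukai \cite{Mu}, which bounds the self-extensions of the cohomology objects of a complex by those of the complex, and which is special to dimension two.

In higher dimension many equivalences of \HK{} manifolds are now available. Autoequivalences were constructed in \cite{HT,P,Ad}. G.~and M.~Kapustka \cite{KK} showed that the hyperholomorphic bundles of Markman \cite{Mar1} are kernels of twisted equivalences, and this method was developed in \cite{MSYZ,Z,HaS}. Taelman \cite{T} and Beckmann \cite{Be} found strong restrictions on the action of an equivalence on cohomology. These results give no upper bound for the kernel of that action. To our knowledge, the group of autoequivalences has not been determined for any \HK{} manifold of dimension greater than two, with or without a twist by a torsion Brauer class. The following question combines \cite[Problems 7.2 and 7.3]{KK}.

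\begin{prob}\label{prob}
Do the known constructions give all derived equivalences between fourfolds of $K3^{[2]}$-type? What is the group of autoequivalences of such a fourfold, for instance of a double EPW sextic?
\end{prob}

We answer it at the very general point of the families of equivalences of \cite[\S 3]{KK}. Let $X$ be a fourfold of $K3^{[2]}$-type. Let $\delta\in H^2(X,\ZZ)$ have square $-2$ and divisibility $2$, let $e\in\delta^\perp$ be primitive and isotropic, and let $r\geq 2$. Put
\begin{equation}\label{alpha}
\alpha=\Big[\frac er+\frac\delta2\Big]\in H^2(X,\oo_X^*)_{\rm tors}.
\end{equation}
Then there are a second twisted fourfold $(Y,\beta)$ and an equivalence of $r$-cyclic type
$$\Phi_\K\colon D^b(Y,\beta)\longrightarrow D^b(X,\alpha),$$
given by a twisted vector bundle $\K$ of rank $2r^2$ (see Section \ref{cyclic}). We call an equivalence \emph{standard} if it is a composition of an isomorphism of manifolds, the tensor product with a possibly twisted line bundle, and a shift.

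\begin{thm}\label{main}
Let $X$ be a very general \HK{} fourfold of $K3^{[2]}$-type and let $\alpha$ be as in \eqref{alpha}. Let $Z$ be a connected compact complex manifold, $\gamma\in H^2(Z,\oo_Z^*)$, and let
$$\Phi\colon D^b(Z,\gamma)\longrightarrow D^b(X,\alpha)$$
be a Fourier--Mukai equivalence. Then either $\Phi$ or $\Phi_\K^{-1}\circ\Phi$ is standard.
\end{thm}

\begin{cor}\label{aut}
For $(X,\alpha)$ as in Theorem \ref{main}, the group of Fourier--Mukai autoequivalences of $D^b(X,\alpha)$ is $\ZZ$, generated by the shift. There are exactly two twisted Fourier--Mukai partners, $(X,\alpha)$ and $(Y,\beta)$, and up to shift $\K$ is the only kernel of an equivalence between them.
\end{cor}

The kernel of $\Phi$ is an arbitrary complex, and nothing is assumed about its action on cohomology. For $r=2$, the class $\alpha$ is obtained by parallel transport from one half of the polarisation of a double EPW sextic, where it is trivial. So in this case $D^b(X,\alpha)$ is a deformation of the derived category of a double EPW sextic, and $\Phi_\K$ is a deformation of its equivalence with the dual double EPW sextic \cite[\S 5.1]{KK}. A very general $X$ is not projective, and we do not solve Problem \ref{prob} for the double EPW sextics themselves.

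The proof has three ingredients. The first replaces Mukai's lemma. If two objects of a Calabi--Yau category of dimension four are orthogonal, then the Euler pairing of their total cohomology objects is bounded above in terms of the homomorphisms between the latter (Lemma \ref{mukai}). We apply this to $\Phi(\oo_z)$ and $\Phi(\oo_{z'})$.

The second ingredient gives a lower bound for the same pairing. In Section \ref{perverse} we show that $\Phi_\K$ identifies two hearts of finite length, consisting of perverse coherent sheaves in the sense of \cite{AB,Ka}. This is a four-dimensional counterpart of results on K3 surfaces in \cite{BBH,H2}. It comes from a generic vanishing argument in the spirit of \cite{GL}, together with Verbitsky's Lefschetz theorem for hyperholomorphic bundles \cite{V1}.

To compare the two bounds we must exclude homomorphisms which factor through a skyscraper sheaf. This is the role of the following result, valid for every Brauer class, including the trivial one.

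\begin{thm}\label{move}
Let $X$ be a very general fourfold of $K3^{[2]}$-type, let $\alpha\in H^2(X,\oo_X^*)_{\rm tors}$ be arbitrary, and let $\Phi\colon D^b(Z,\gamma)\to D^b(X,\alpha)$ be a Fourier--Mukai equivalence. Fix $p\in X$. Then for all $z$ outside a proper analytic subset of $Z$, the cohomology sheaves of $\Phi(\oo_z)$ are locally free at $p$.
\end{thm}

We prove it in Section \ref{singular}. As in \cite{KLV}, we use the density of monodromy orbits \cite{V4} to pass from one fourfold to another. A point violating the theorem would produce a finite orbit for the automorphism group of a very general Wehler K3 surface, which is impossible by a theorem of Cantat and Dujardin \cite{CD}. Theorem \ref{main} and Corollary \ref{aut} are proved in Section \ref{proofs}. The last section lists some questions which remain open.

\section{Preliminaries}

Here we fix conventions and recall the equivalences that we are going to study.

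\subsection{Brauer classes}\label{brauer}
For a complex manifold $Z$ and $\gamma\in H^2(Z,\oo_Z^*)$, we write $D^b(Z,\gamma)$ for the derived category of $\gamma$-twisted $\oo_Z$-modules with bounded coherent cohomology \cite{Ca}. A \emph{Fourier--Mukai equivalence} is a functor given by a kernel on the product, with an inverse which is also given by a kernel. For $E\in D^b(Z,\gamma)$ let
$$\Sing(E)\subset Z$$
be the set of points at which some cohomology sheaf $\cH^i(E)$ is not locally free. If $Z$ is connected, this is the proper analytic subset on which the total dimension of the derived fibre of $E$ exceeds its generic value.

Let $X$ be of $K3^{[2]}$-type, with Beauville--Bogomolov form $q$. Recall that
\begin{equation}\label{fujiki}
\int_X x^2y^2=q(x)q(y)+2q(x,y)^2,\qquad \int_Xc_2(X)x^2=30q(x),\qquad \int_Xc_2(X)^2=828 .
\end{equation}
As $H^3(X,\ZZ)=0$, a class of order dividing $N$ in $H^2(X,\oo_X^*)$ has the form $\alpha=[B]$ with $B\in\frac1NH^2(X,\ZZ)$. We always represent it by a locally constant cocycle with values in $\mu_N$, of class $B$ modulo $H^2(X,\ZZ)$. Such a cocycle extends to all small deformations of $X$, and $N$-th tensor powers of twisted sheaves are untwisted. Twisted complexes then have a Chern character, which is a rational Hodge class and satisfies
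$$\chi(E,F)=\int_X\ch(E)^\vee\ch(F)\td(X).$$
With a suitable sign convention, $e^B\ch(E)$ is the Chern character of a class in topological K-theory (cf.~\cite[\S 1]{HS}). The Serre functor of $D^b(X,\alpha)$ is $[4]$.

\subsection{Very general fourfolds}\label{general}
By \emph{very general} we mean that the period lies outside a countable union of locally closed analytic subsets of positive codimension in the $21$-dimensional period domain. We require three properties.
\begin{enumerate}
\item[(G1)] The Hodge group of $H^2(X,\QQ)$ is the full special orthogonal group.
\item[(G2)] Every proper closed analytic subset of $X$ is finite (see \cite{V2}).
\item[(G3)] The condition stated after Lemma \ref{count}.
\end{enumerate}
Since $H^4(X,\QQ)=\operatorname{Sym}^2H^2(X,\QQ)$, property (G1) implies that the Hodge classes of $X$ are spanned by $1$, $c_2(X)$ and the class of a point. In particular $\Pic(X)=0$. Moreover $\pm1$ are the only Hodge isometries of $H^2(X,\QQ)$. Automorphisms act faithfully on $H^2$ in this deformation type, so $\Aut(X)$ is trivial.

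By (G2), the set $\Sing(E)$ is finite for every $E$. The reflexive $\alpha$-twisted sheaves form an abelian category of finite length, equivalent to the category of coherent twisted sheaves modulo those with finite support. All of them have $c_1=0$. Thus a reflexive sheaf is slope-stable, for any K\"ahler class, exactly when it has no subsheaf of intermediate rank. It is polystable exactly when it is semisimple in this category.

\subsection{Equivalences of $r$-cyclic type}\label{cyclic}
Write the $K3^{[2]}$ lattice as $\Lambda=\Lambda_{K3}\oplus\ZZ\delta$. Let $e,f$ be the standard basis of a hyperbolic plane in $\Lambda_{K3}$. Fix $r\geq2$ and $s\geq 1$ coprime to $r$, and let $\rho_r$ be the reflection in $e-rf$. It is not integral, since $\rho_r(f)=e/r$.

\begin{thm}[{\cite{Mar1}, \cite[Theorem 2.3 and \S 3]{KK}}]\label{markman}
Let $X$ be a fourfold of $K3^{[2]}$-type and let $\alpha$ be as in \eqref{alpha}. There are a fourfold $Y$ of $K3^{[2]}$-type, markings of $X$ and $Y$ for which $\rho_r$ is a Hodge isometry, and an $\alpha\boxtimes\beta^{-1}$-twisted vector bundle $\K$ of rank $2r^2$ on $X\times Y$, where $\beta=[\pm se/r+\delta/2]$, such that:
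\begin{enumerate}
\item $\sEnd(\K)$ is hyperholomorphic for a product \HK{} metric;
\item $\K$ is the kernel of an equivalence, with inverse kernel $\K^\vee[4]$.
\end{enumerate}
\end{thm}

Part (2) does not need projectivity. The restrictions of $\K$ to the fibres of either projection are simple and pairwise orthogonal by the proof of \cite[Theorem 2.3]{KK}. The argument of \cite[\S 5]{Br}, which is local near the diagonal, then identifies both convolutions of $\K$ and $\K^\vee[4]$ with the structure sheaf of the diagonal.

Write $\K_y=\K|_{X\times\{y\}}$ and $\K_x=\K|_{\{x\}\times Y}$. We normalise $\Phi_\K$ to have kernel $\K[2]$, and denote its inverse by $\Psi$. So
\begin{equation}\label{images}
\Phi_\K(\oo_y[-2])=\K_y,\qquad \Psi(\oo_x[-2])=\K_x^\vee .
\end{equation}
From now on $X$ is very general. Since $\rho_r$ is an automorphism of the period domain, we may and do assume that $Y$ satisfies (G1)--(G3) too.

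\begin{lem}\label{stable}
The bundles $\K_y$ are stable. If $F$ is a stable reflexive $\alpha$-twisted sheaf, then $F\otimes\K_y^\vee$ is polystable. The same holds on $Y$ for the bundles $\K_x^\vee$.
\end{lem}
\begin{proof}
The bundle $\sEnd(\K_y)$ is hyperholomorphic, hence polystable. Let $F'\subset\K_y$ be a non-zero reflexive subsheaf. Then $\sHom(\K_y,F')\subset\sEnd(\K_y)$ is polystable, so its generically surjective map to $\sEnd(F')$ splits. A lift of the identity is a retraction $\K_y\to F'$. As $\K_y$ is simple, $F'=\K_y$.

Let $G$ be the maximal polystable subsheaf of $F\otimes\K_y^\vee$. By \cite{BS}, the sheaf $\sEnd(\K_y^\vee)\otimes G$ is polystable, so $G$ is preserved by $\sEnd(\K_y^\vee)$. Hence $G=F''\otimes\K_y^\vee$ for a non-zero reflexive subsheaf $F''\subset F$, and $F''=F$ by stability.
\end{proof}

\begin{lem}\label{rank}
The rank of every object of $D^b(X,\alpha)$ or $D^b(Y,\beta)$ is divisible by $r^2$.
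\end{lem}
\begin{proof}
In both cases $B=ke/r+\delta/2$ with $k$ coprime to $r$. Let $E$ have rank $n$. The class $e^B\ch(E)$ has integral Chern classes
$$c_1=nB,\qquad c_2=\binom n2B^2-\ch_2(E).$$
The first gives $r\mid n$. By (G1), $\ch_2(E)$ is a multiple of the second Chern class of the fourfold. So \eqref{fujiki} gives $\int c_2f^2=k^2n(n-1)/r^2$. This is an integer, and $k^2(n-1)$ is coprime to $r$.
\end{proof}

\begin{lem}\label{index}
Every $E\in D^b(X,\alpha)$ satisfies $r^2\chi(E,E)\geq \rk(E)\rk(\Psi E)$.
\end{lem}
\begin{proof}
The Euler form on the three-dimensional space of Hodge classes is symmetric. Its signature is $(2,1)$, because $\int c_2(X)^2>0$. The classes $u=\ch(\oo_x)$ and $v=\ch(\K_y)$ are isotropic and $\chi(u,v)=2r^2$, so their orthogonal complement is positive. We have $\chi(\oo_x,E)=\rk E$ and $\chi(\K_y,E)=\rk\Psi E$. Hence the projection of $\ch(E)$ to the plane $\langle u,v\rangle$ has square $\rk(E)\rk(\Psi E)/r^2$.
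\end{proof}

\section{Perverse sheaves and equivalences of $r$-cyclic type}\label{perverse}

To use Lemma \ref{index} we need a heart on which both ranks are non-negative. We construct it in this section.

\subsection{The heart}
For $E\in D^b(X,\alpha)$ let $H^j_x(E)$ be the local cohomology of the stalk $E_x$ with respect to the maximal ideal of $\oo_{X,x}$. Define
\begin{align*}
\pD^{\leq0}&=\{E:\ \cH^i(E)\text{ has finite support for }i\geq1\text{ and vanishes for }i\geq3\},\\
\pD^{\geq0}&=\{E:\ \cH^i(E)=0\text{ for }i<0,\text{ and }H^j_x(E)=0\text{ for }j<2\text{ and all }x\}.
\end{align*}
This is the middle perversity of \cite{AB,Ka}. Thanks to (G2), its properties can be checked directly.

\begin{prop}\label{heart}
These subcategories define a bounded t-structure. Its cohomology objects $\pH^i(E)$ agree with $\cH^i(E)$ outside $\Sing(E)$. Its heart $\A_X$ has finite length, and the simple objects are:
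\begin{enumerate}
\item the objects $\oo_x[-2]$;
\item one object $A$ for each stable reflexive twisted sheaf $F$, fitting in an exact sequence
\begin{equation}\label{IC}
0\to M[-2]\to F\to A\to0
\end{equation}
in $\A_X$, where $M$ is a sheaf of finite length. If $F$ is locally free, then $A=F$.
\end{enumerate}
\end{prop}
\begin{proof}
An object of $\pD^{\leq0}$ is built from a complex in degrees $\leq0$ and from objects $\oo_x[-j]$ with $j\leq2$. None of these has a non-zero map to an object of $\pD^{\geq1}$.

Given $E$, put $S=\Sing(E)$ and $E_1=\tau^{\geq1}E$. If a sheaf is locally free on a punctured neighbourhood of $x$, then its groups $H^j_x$ have finite length for $j<4$, by local duality. So the truncation $C$ in degrees $\leq2$ of the algebraic local cohomology complex of $E_1$ along $S$ has cohomology of finite length. The cone $E_2$ of $C\to E_1$ lies in $\pD^{\geq1}$. The fibre of $E\to E_2$ is an extension of $C$ by $\tau^{\leq0}E$, so it lies in $\pD^{\leq0}$. This gives a bounded t-structure whose truncations are the usual ones outside $S$.

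The objects of $\A_X$ of rank zero are the $M[-2]$ with $M$ of finite length. Reflexive sheaves belong to $\A_X$. For any $H\in\A_X$ the sheaf $F=\cH^0(H)$ has depth at least two, so it is reflexive. The morphism $F\to H$ has kernel and cokernel of rank zero in $\A_X$. If $F$ has a reflexive subsheaf of intermediate rank, its image is a subobject of $H$ of intermediate rank. By induction on the rank it remains to consider a stable $F$.

Such an $F$ has no non-zero quotient of rank zero in $\A_X$, as $\Hom(F,M[-2])=0$. Its proper subobjects are therefore of the form $M[-2]$. For each of them, $M$ injects into $\bigoplus_xH^2_x(F)$, since $H^1_x$ of the quotient vanishes. This module has finite length, and it is zero when $F$ is locally free. Taking $M$ maximal gives \eqref{IC} with $A$ simple.
\end{proof}

We call the simple objects $\oo_x[-2]$ and $\K_y$ of $\A_X$ \emph{light}, and all the other simple objects \emph{heavy}. Similarly, the light objects of $\A_Y$ are the $\oo_y[-2]$ and the $\K_x^\vee$. By \eqref{images}, $\Psi$ is a bijection on light objects.

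\subsection{A Lefschetz lemma}
Let $\sigma$ be a holomorphic symplectic form on $X$, so that $\bar\sigma$ generates $H^2(X,\oo_X)$. For vector bundles the next lemma is due to Verbitsky \cite{V1}. We have to allow isolated singularities.

\begin{lem}\label{lefschetz}
For an untwisted polystable reflexive sheaf $G$ on $X$, the cup product
$$\bar\sigma\colon H^1(X,G)\to H^3(X,G)$$
is injective.
\end{lem}
\begin{proof}
We can assume that $G$ is stable and $G\neq\oo_X$. Let $S=\Sing(G)$ and $U=X\setminus S$, and fix a \HK{} metric. By \cite{BS}, $G|_U$ has an admissible Hermite--Einstein connection $\nabla$. Since $c_1(G)=0$ and $c_2(G)$ is a multiple of $c_2(X)$, this connection is hyperholomorphic \cite[Theorem 3.19]{V3}. So the operator $\bar\sigma\wedge$ commutes with the Dolbeault Laplacians of $G|_U$ and $G^\vee|_U$, this being a local identity \cite{V1}.

Let $\xi\in H^1(X,G)$. Take a \v Cech cover in which each point of $S$ lies in a single open set. A partition of unity then turns $\xi$ into a $\db$-closed $(0,1)$-form $\eta$ with compact support in $U$. We first make $\eta$ harmonic.

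Smooth sections $u$ of $G$ with compact support in $U$ satisfy
$$\|u\|^2\leq C\|\nabla u\|^2=2C\|\db u\|^2$$
for a constant $C$. Otherwise there would be a sequence with $\|u_k\|=1$ and $\|\nabla u_k\|\to0$. By Kato's inequality, $|u_k|$ would tend to a non-zero constant in $L^2(X)$. A subsequence of $u_k$ would then converge locally to a non-zero parallel section of $G|_U$, against stability. Consequently $\|\eta-\db u\|$ attains its minimum at some $u$ in the completion for the norm $\|\nabla u\|$. This $u$ is smooth on $U$, and
$$\psi=\eta-\db u$$
is harmonic, with $(\eta,\psi)_{L^2}=\|\psi\|^2$.

On a punctured neighbourhood of $S$ we have $\nabla^*\nabla u=0$, so $|u|$ is subharmonic there. As $|u|\in W^{1,2}(X)$ and $S$ has capacity zero, $|u|$ is subharmonic across $S$, hence bounded. The real dimension being $8$, the Caccioppoli inequality gives
\begin{equation}\label{annulus}
\int_{\varepsilon\leq \operatorname{dist}(\cdot,S)\leq2\varepsilon}|\psi|^2=O(\varepsilon^6).
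\end{equation}

Trivialise the canonical bundle by $\sigma^2$. The antilinear Hodge star sends $\psi$ to a harmonic $(0,3)$-form with values in $G^\vee$. We can write it uniquely as $\bar\sigma\wedge\psi'$, with $\psi'$ of type $(0,1)$. Then $\psi'$ is killed by the Laplacian, and $|\psi'|$ is a constant multiple of $|\psi|$. Integrating by parts against a cut-off function with gradient $O(\varepsilon^{-1})$ and using \eqref{annulus}, we obtain $\db\psi'=0$.

The local cohomology of $\oo_X$ along $S$ vanishes in degrees less than $4$, so
$$\Ext^1_X(G,\oo_X)=H^1(U,G^\vee),\qquad H^2(X,\oo_X)=H^2(U,\oo_U).$$
Thus $\psi'$ defines a class $\xi'\in\Ext^1_X(G,\oo_X)$. The product $\xi'\circ\xi\in H^2(X,\oo_X)$ is represented by the contraction of $\psi'\wedge\eta$, which has compact support in $U$. Therefore $\int_X\sigma^2\bar\sigma\,(\xi'\circ\xi)$ is a non-zero constant times $(\eta,\psi)_{L^2}=\|\psi\|^2$.

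If $\bar\sigma\xi=0$, we conclude that $\psi=0$, that is $\eta=\db u$ on $U$. Then $u$ is holomorphic near $S$ and extends across $S$ by reflexivity. So $\xi=0$.
\end{proof}

\subsection{Exactness}

\begin{lem}\label{gv}
If $F$ is a stable reflexive $\alpha$-twisted sheaf, then $\cH^j(\Psi F)$ has rank zero for $j<0$.
\end{lem}
\begin{proof}
Take $y\notin\Sing(\Psi F)$ with $\K_y\not\simeq F$, and put $G=F\otimes\K_y^\vee$. Near $y$ the complex $\Psi F$ is a direct sum of shifted free sheaves. So
$$H^k(X,G)=\Ext^k(\K_y,F)=\Ext^{k+2}(\oo_y,\Psi F)$$
has dimension $\rk\cH^{k-2}(\Psi F)$. It suffices to show that $H^0(X,G)=H^1(X,G)=0$. The first vanishing follows from stability.

Since $\Ext^*(\oo_y,\oo_Y)$ lives in a single degree, the group $\Ext^2(\oo_y,\oo_y)$ acts by zero on $\Ext^*(\oo_y,\Psi F)$. Equivalently, $\Ext^2(\K_y,\K_y)$ acts by zero on $H^*(X,G)$. In particular $\bar\sigma$ acts by zero. By Lemmas \ref{stable} and \ref{lefschetz}, $H^1(X,G)=0$.
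\end{proof}

\begin{prop}\label{exact}
We have $\Psi(\A_X)=\A_Y$.
\end{prop}
\begin{proof}
Let $A\in\A_X$ be simple. We claim that $\Psi A\in\pD^{\geq0}$. This is clear if $A$ is light. Otherwise \eqref{IC} gives a triangle
$$\Psi F\to\Psi A\to L[1],$$
where $L=\Psi(M[-2])$ is an iterated extension of bundles $\K_x^\vee$.

Suppose that the lowest non-zero object $\pH^j(\Psi A)$ has $j<0$. A simple subobject $A'$ of it gives a non-zero morphism $w\colon A'[-j]\to\Psi A$. If $A'$ is light, then $\Psi^{-1}A'\in\A_X$. So $w$ gives a morphism of negative degree between objects of $\A_X$, which is impossible. If $A'$ is heavy, then $\Hom(A'[-j],L[1])=\Ext^{j+1}(A',L)=0$, and $w$ factors through $\Psi F$. At a general point of $Y$, the map $\cH^j(w)$ is injective and non-zero. This contradicts Lemma \ref{gv}, and the claim follows.

Hence $\Psi$ preserves $\pD^{\geq0}$. Exchanging $X$ and $Y$, we see that $\Psi^{-1}$ does too. So the two t-structures correspond.
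\end{proof}

\begin{cor}\label{heavy}
The pair $(\rk A,\rk\Psi A)$ equals $(0,2r^2)$ for $A=\oo_x[-2]$ and $(2r^2,0)$ for $A=\K_y$. If $A$ is heavy, both entries are at least $r^2$.
\end{cor}
\begin{proof}
If $A$ is heavy, so is $\Psi A$ by Proposition \ref{exact}. Both then have positive rank, and Lemma \ref{rank} applies.
\end{proof}

\section{Singular points of complexes on very general fourfolds}\label{singular}

This section contains the proof of Theorem \ref{move}. It is independent of Section \ref{perverse}.

\subsection{Families of complexes}
Let $\X\to T$ be a Kuranishi family of fourfolds of $K3^{[2]}$-type over a ball, and let $a\in H^2(\X,\mu_N)$. By a \emph{family of complexes} we mean a connected complex manifold $P$, a holomorphic map $\pi\colon P\to T$, and an object $\E\in D^b(\X\times_TP,a)$. Its derived fibres are denoted by $\E_b$. The \emph{vertical Kodaira--Spencer map} is the usual map $\ker d\pi_b\to\Ext^1(\E_b,\E_b)$.

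\begin{lem}\label{count}
There are countably many families of complexes such that every $a$-twisted complex on every fibre of $\X\to T$ occurs in one of them, and such that each has the following properties.
\begin{enumerate}
\item The maps $d\pi$ and the vertical Kodaira--Spencer maps have constant rank, and the dimensions of the spaces $\Ext^k(\E_b,\E_b)$ are constant.
\item Each $\cH^i(\E)$ is an extension of a flat family $\F^i$ of torsion-free sheaves by a flat family of torsion sheaves.
\item Either $\Sing(\E_b)$ is infinite for all $b$, or it consists of distinct points $p_1(b),\dots,p_m(b)$, where the $p_j\colon P\to\X$ are holomorphic maps of constant rank.
\end{enumerate}
\end{lem}
\begin{proof}
Every complex on a fibre is represented by a flat antiholomorphic superconnection on a graded smooth twisted vector bundle $V$. This is proved in \cite{Bl} and \cite[Chapter 5]{BSW}. The twist makes no difference to the construction, since it is trivialised by a smooth twisted line bundle (see also the case of gerbes in \cite{Bl}). There are countably many $V$ up to isomorphism, so we fix one, with a connection $\nabla$.

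Describe the fibres $\X_t$ by Beltrami differentials $\varphi_t$ on $\X_0$, depending holomorphically on $t$. A superconnection over $\X_t$ takes the form
$$D=\nabla^{0,1}+\varphi_t\lrcorner\nabla^{1,0}+\theta,$$
with $\theta\in A^{0,*}(\X_0,\operatorname{End}V)$ of total degree one. The flatness equation is holomorphic in $t$ and quadratic in $\theta$. Its linearisation in $\theta$ is part of the elliptic complex $(A^{0,*}(\operatorname{End}V),[D,\cdot\,])$.

So Kuranishi's argument applies as it does for vector bundles \cite[Chapter VII]{Ko}. Fix a Sobolev norm of high order and a solution $(t_0,\theta_0)$. By the implicit function theorem, every nearby solution is gauge equivalent to one with $\theta-\theta_0$ small and killed by the adjoint of $[D_0,\cdot\,]$. The solutions in this slice are smooth and form a finite-dimensional analytic set. Over any complex manifold $P$ in this set they define a flat superconnection on $\X\times_TP$, hence a family of complexes. The space of all solutions is a separable metric space, so it is covered by countably many such neighbourhoods. This gives countably many families containing all the complexes.

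By semicontinuity and generic flatness, any family satisfies (1)--(3) locally on the complement of a nowhere dense analytic subset of its base. We cover this complement by countably many small open sets, write the analytic subset as a countable union of manifolds, and conclude by induction on the dimension.
\end{proof}

Cover the period domain by countably many balls $T$. Choose families as in Lemma \ref{count} for each $T$, each $N$ and each $a$. We can now state the condition postponed in Section \ref{general}.
\begin{enumerate}
\item[(G3)] The period of $X$ does not lie in $\pi(P)$ for any of these families for which $\pi$ is not a submersion.
\end{enumerate}
By the constant rank theorem, this excludes countably many locally closed submanifolds of positive codimension. Note that a fourfold with $\Pic=0$ is determined by its period, by the global Torelli theorem \cite{Mar2}.

\subsection{Two special fourfolds}
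We say that a period is \emph{irrational} if the real plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$ contains no non-zero rational vector. We use the following two theorems.
\begin{itemize}
\item The $O(\Lambda)$-orbit of an irrational period is dense in the period domain (Verbitsky \cite{V4}).
\item Let $S\subset\PP^1\times\PP^1\times\PP^1$ be a very general Wehler surface, that is, a very general K3 surface of tridegree $(2,2,2)$. Then $\Aut(S)$ has no finite orbit (Cantat and Dujardin \cite[Theorem A]{CD}).
\end{itemize}
Using Baire's theorem, fix a projective fourfold $X_0$ of $K3^{[2]}$-type with irrational period and $\Pic(X_0)=\ZZ h$, where $h$ is ample. Fix also a surface $S$ as above with irrational period, and put $X_1=S^{[2]}$.

\begin{lem}\label{dense}
Over any non-empty open subset of $T$, the family $\X\to T$ has fibres isomorphic to $X_0$ and fibres isomorphic to $X_1$.
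\end{lem}
\begin{proof}
By density there are fibres whose second cohomology lattice is Hodge isometric to that of $X_i$. They are bimeromorphic to $X_i$ by the global Torelli theorem \cite[\S 9]{Mar2}. They are isomorphic to $X_i$ if $\Pic(X_i)$ has no class of square $-10$ and divisibility $2$, because these classes define all flopping walls \cite{BHT}.

For $X_0$ this is clear. On $X_1$ such a class would be $2\lambda+k\delta$ with $\lambda\in\Pic(S)$ and $k^2=5+2\lambda^2$. The lattice $\Pic(S)$ is generated by three isotropic classes with mutual products $2$, so $4\mid\lambda^2$. This would give $k^2\equiv5\pmod 8$.
\end{proof}

\subsection{Proof of Theorem \ref{move}}
Fix $N$ such that $\alpha$ comes from $H^2(X,\mu_N)$. All twists below come from $\mu_N$-classes.

\begin{defi}
An \emph{anchored family} over an open set $U\subset T$ is a family of complexes for which $\pi\colon P\to U$ is a surjective submersion, together with a holomorphic section $p\colon U\to\X$, such that for all $b\in P$:
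\begin{enumerate}
\item $\Ext^{<0}(\E_b,\E_b)=0$ and $\Hom(\E_b,\E_b)=\CC$;
\item the vertical Kodaira--Spencer map at $b$ is surjective;
\item $\Sing(\E_b)$ is finite and contains $p(\pi(b))$.
\end{enumerate}
\end{defi}

Suppose that Theorem \ref{move} fails for $p\in X$. The total dimension of the derived fibre of the kernel of $\Phi$ is upper semicontinuous on $Z\times X$. Hence there is a dense Zariski open set $Z^\circ\subset Z$ with $p\in\Sing(\Phi\oo_z)$ for all $z\in Z^\circ$. We derive a contradiction in four steps.

\medskip
\noindent\textbf{Step 1. There is an anchored family.}
Write $X=\X_{t_0}$. Each $\Phi(\oo_z)$ is a member $\E_b$ of one of the chosen families, and by (G3) the corresponding map $\pi$ is a submersion. Apply $\Phi^{-1}$ to the family over the manifold $P_{t_0}=\pi^{-1}(t_0)$. Being a sheaf of length one is an open condition. So near $b$ there is a holomorphic map $g$ from $P_{t_0}$ to $Z$ with $\E_{b'}\simeq\Phi(\oo_{g(b')})$.

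In this way $Z^\circ$ is covered by the images of countably many holomorphic maps. By Sard's theorem, one of them is a submersion at a point $b$ with $g(b)\in Z^\circ$. Under the identification
$$\Ext^1(\E_b,\E_b)=\Ext^1(\oo_{g(b)},\oo_{g(b)})=T_{g(b)}Z,$$
the vertical Kodaira--Spencer map is $dg_b$. By Lemma \ref{count}(1), conditions (1) and (2) of the definition hold on all of $P$.

The set $\Sing(\E_{b'})$ is finite and contains $p$ for all $b'\in P_{t_0}$ near $b$. So one of the maps $p_j$ is constant on $P_{t_0}$ near $b$, and its rank at $b$ is $\dim T$. This rank is constant, so $p_j$ is locally constant on every fibre of $\pi$. We replace $P$ by a relatively compact product neighbourhood of $b$, and set $U=\pi(P)$. Then $p_j$ factors through a section over $U$, as required.

\medskip
\noindent\textbf{Step 2. Its members on $X_0$ are bounded.}
Let $\mathfrak B$ be the set of twisted complexes $\phi^*\E_b$, where $b\in P$ and $\phi\colon X_0\to\X_{\pi(b)}$ is an isomorphism. Only finitely many twists occur. We claim that $\mathfrak B$ is bounded, that is, contained in an algebraic family of finite type.

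By Lemma \ref{count}(2), the complexes $\E_b$ are iterated extensions of finitely many shifts of the sheaves $\F^i_b$ and of sheaves of constant finite length. So it suffices to bound the sheaves $F=\phi^*\F^i_b$.

The Chern character of $\F^i_b$ is locally constant in $b$. Over $t_0$ it is a polynomial in the second Chern class of the fourfold, by (G1). Hence $\ch(F)$ does not depend on $b$ and $\phi$, and $c_1(F)=0$.

Let $F''$ be a torsion-free quotient of $F$ of rank $k>0$. Write $(\det F'')^{\otimes N}=\oo_{X_0}(-mh)$. The natural map $F^{\otimes kN}\to\oo_{X_0}(-mh)$ is non-zero, so
$$h^0(X_0,\oo_{X_0}(mh))\leq\dim\Hom\big((\F^i_b)^{\otimes kN},\oo\big).$$
The right hand side is bounded on $P$, by semicontinuity and relative compactness. So $m$ is bounded above. Thus the sheaves $F$ have a fixed Hilbert polynomial and bounded Harder--Narasimhan slopes. The boundedness theorem of Maruyama and Simpson proves the claim (see \cite[\S 2]{Y} for twisted sheaves).

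\medskip
For a fourfold $W$ of $K3^{[2]}$-type we now define a subset $\Sigma(W)\subset W$. It consists of the points $p(0)$, for all anchored families over neighbourhoods of the origin of the Kuranishi space of $W$ with the following property: all complexes $\phi^*\E_b$ on $X_0$ obtained from the family belong to the set $\mathfrak B$ of Step 2.

The set $\Sigma(W)$ depends only on $W$, so it is invariant under $\Aut(W)$. A Kuranishi family is universal at each of its points. So for any such anchored family over $U$ we have
\begin{equation}\label{open}
p(t)\in\Sigma(\X_t)\quad\text{for all }t\in U.
\end{equation}

\medskip
\noindent\textbf{Step 3. The set $\Sigma(X_0)$ is finite.}
Simple complexes on $X_0$ without negative self-extensions are parametrised by an algebraic space locally of finite type \cite{L}. The twisted case follows by passing to a Brauer--Severi variety. By Step 2, those which belong to $\mathfrak B$ lie in an open subspace $M$ of finite type.

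Consider the irreducible components $M_j$ of $M$ whose general member has finite singular set. Let $C_j\subset X_0$ be the set of points $w$ such that $w\in\Sing(E)$ for general $E\in M_j$. Any finite subset of $C_j$ lies in the singular set of a general member. Hence $C_j$ is finite.

Let $w\in\Sigma(X_0)$. The fibre over the origin of a corresponding anchored family is an analytic family of complexes on the projective manifold $X_0$. It induces a holomorphic map to $M$. By condition (2), this map is surjective on Zariski tangent spaces. Its source is smooth, so its image contains a non-empty open subset of $M$ in the analytic topology. All complexes in this subset have a finite singular set containing $w$. These conditions are constructible, so $w\in C_j$ for some $j$.

\medskip
\noindent\textbf{Step 4. Conclusion.}
By \eqref{open} and Lemma \ref{dense}, the family of Step 1 shows that $\Sigma(X_1)$ is not empty. Take $m$ distinct points of $\Sigma(X_1)$. They extend to $m$ sections which are disjoint over a neighbourhood of the origin of the Kuranishi space of $X_1$. Some fibre over this neighbourhood is isomorphic to $X_0$, and \eqref{open} gives $m\leq|\Sigma(X_0)|$.

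So $\Sigma(X_1)$ is a non-empty finite subset of $S^{[2]}$ which is invariant under $\Aut(S)$. The supports of its elements form a non-empty finite invariant subset of $S$. This contradicts the choice of $S$. \qed

\section{Twisted derived equivalences of very general fourfolds}\label{proofs}

We now combine the two preceding sections.

\subsection{A Mukai lemma in dimension four}
We write $\hom$ and $\ext^k$ for the dimensions of $\Hom$ and $\Ext^k$.

\begin{lem}\label{mukai}
Let $\mathcal D$ be a $\CC$-linear triangulated category with finite-dimensional morphism spaces, Serre functor $[4]$ and a bounded t-structure. Let $E,E'$ be objects with $\Ext^*(E,E')=0$. Put $H=\bigoplus_iH^i(E)$ and $H'=\bigoplus_iH^i(E')$. Then
$$\chi(H,H')\leq2\hom(H,H')+2\hom(H',H).$$
Moreover, there is no non-zero morphism from the highest non-zero cohomology object of $E$ to the lowest non-zero cohomology object of $E'$.
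\end{lem}
\begin{proof}
The spectral sequence
$$E_2^{p,q}=\bigoplus_i\Ext^p(H^i(E),H^{i+q}(E'))\Longrightarrow\Ext^{p+q}(E,E')=0$$
is concentrated in the columns $0\leq p\leq4$, by Serre duality. The only differentials which meet the column $p=2$ are $d_2$ from the column $0$ and $d_2$ to the column $4$. Hence
$$\ext^2(H,H')\leq\hom(H,H')+\ext^4(H,H').$$
Now use $\chi\leq\hom+\ext^2+\ext^4$ and $\ext^4(H,H')=\hom(H',H)$. The last assertion holds because no non-zero differential meets the term $E_2^{0,q}$ in the lowest row.
\end{proof}

We return to the situation of Theorem \ref{main}. For $E\in D^b(X,\alpha)$ put
$$H(E)=\bigoplus_i\pH^i(E)\in\A_X .$$
Let $n_A(E)$ be the multiplicity in $H(E)$ of a simple object $A$.

\begin{lem}\label{hom}
If $\Sing(E)\cap\Sing(E')=\emptyset$ and $\Sing(\Psi E)\cap\Sing(\Psi E')=\emptyset$, then
$$\hom(H(E),H(E'))\leq\sum_{A\text{ heavy}}n_A(E)\,n_A(E').$$
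\end{lem}
\begin{proof}
Let $\mathcal L\subset\A_X$ be the Serre subcategory generated by the light objects. The quotient $\A_X/\mathcal L$ has finite length, and its simple objects are the heavy ones, with endomorphism ring $\CC$. So the right hand side bounds the dimension of the space of morphisms in the quotient. It remains to show that the image of a non-zero morphism $H(E)\to H(E')$ is never in $\mathcal L$.

There is no $\Ext^1$ between two non-isomorphic light objects. Indeed, distinct points are orthogonal, so are distinct bundles $\K_y$, and the extensions between $\oo_x[-2]$ and $\K_y$ sit in degree two. Hence an object of $\mathcal L$ is a direct sum of objects with a single type of composition factor. A non-zero image in $\mathcal L$ would therefore give a light object which is both a quotient of $H(E)$ and a subobject of $H(E')$.

Suppose that this object is $\oo_x[-2]$. There is no non-zero morphism, in either direction, between $\oo_x[-2]$ and an object which is a locally free sheaf near $x$. By Proposition \ref{heart} we get $x\in\Sing(E)\cap\Sing(E')$. If the object is $\K_y$, we apply $\Psi$ and Proposition \ref{exact}, and find in the same way that $y\in\Sing(\Psi E)\cap\Sing(\Psi E')$. Both cases are excluded.
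\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $z\in Z$ put
$$E_z=\Phi(\oo_z),\qquad n(z)=\sum_{A\text{ heavy}}n_A(E_z).$$
The pair $(\ch H(E_z),n(z))$ takes countably many values. So it is constant on a subset $Z'\subset Z$ which lies in no proper analytic subset. Fix $z\in Z'$. The sets $\Sing(E_z)$ and $\Sing(\Psi E_z)$ are finite. Apply Theorem \ref{move} to each of their points, for the equivalences $\Phi$ and $\Psi\circ\Phi$ respectively. We obtain $z'\in Z'$, different from $z$, such that $E_z$ and $E_{z'}$ satisfy the hypothesis of Lemma \ref{hom}.

Put $H=H(E_z)$, $H'=H(E_{z'})$ and $n=n(z)=n(z')$. We have $\ch H=\ch H'$ and $\Ext^*(E_z,E_{z'})=0$. Using in turn Corollary \ref{heavy}, Lemma \ref{index}, and Lemmas \ref{mukai} and \ref{hom}, we get
\begin{equation}\label{chain}
r^2n^2\ \leq\ \frac{\rk(H)\rk(\Psi H)}{r^2}\ \leq\ \chi(H,H')\ \leq\ 4\sum_{A\text{ heavy}}n_A(E_z)\,n_A(E_{z'})\ \leq\ 4n^2 .
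\end{equation}
Since $r\geq2$, all these inequalities are equalities.

Suppose that $n>0$. By the first equality and Corollary \ref{heavy}, neither $H$ nor $H'$ has a light factor. By the last equality, all factors of $H$ and $H'$ are isomorphic to one simple object. Then the highest cohomology object of $E_z$ has a non-zero morphism to the lowest one of $E_{z'}$. This contradicts Lemma \ref{mukai}.

So $n=0$, and \eqref{chain} gives $\rk(H)\rk(\Psi H)=0$. By Proposition \ref{exact}, this means that $E_z$ or $\Psi E_z$ has finite support. We show that $\Phi$ is standard in the first case. In the second case the same argument applies to $\Psi\circ\Phi$.

By semicontinuity, $E_w$ has finite support for all $w$ near $z$. A simple complex with finite support and no negative self-extensions is a shift of a sheaf supported at one point \cite[Lemma 4.5]{H1}. Being simple, this sheaf has length one. By orthogonality, the points obtained for different $w$ are distinct.

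Now let $w'\in Z$ be arbitrary. The support of $E_{w'}$ misses all but at most one of these points, so it is finite by (G2). Hence $\Phi$ takes every skyscraper sheaf to a shifted skyscraper sheaf. The shift is constant because $Z$ is connected. As in \cite[Corollary 5.23]{H1}, the kernel of $\Phi$ is then a shifted twisted line bundle on the graph of a holomorphic map $g\colon Z\to X$. The map $g$ is injective by orthogonality. It is surjective because a point outside its image would be orthogonal to the whole category. So $g$ is an isomorphism and $\Phi$ is standard. \qed

\begin{proof}[Proof of Corollary \ref{aut}]
The fourfolds $X$ and $Y$ are not isomorphic. Otherwise, composing $\rho_r$ with the action of an isomorphism, we would obtain a non-integral Hodge isometry of $H^2(X,\QQ)$, whereas the only Hodge isometries are $\pm1$. By Theorem \ref{main} there are thus exactly two partners, and every autoequivalence is standard. The groups $\Aut(X)$ and $\Pic(X)$ are trivial, so a standard autoequivalence is a shift. The uniqueness of $\K$ follows.
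\end{proof}

\section{Summary}

At the very general point of a family of equivalences of $r$-cyclic type, the hyperholomorphic construction produces all the equivalences there are. In particular, the bundle $\K$ does not depend there on the twistor path used to construct it.

The assumption $r\geq2$ enters the argument through Theorem \ref{markman} and through the constant $4$ in \eqref{chain}. Some restriction on the twist is necessary. For $\alpha=0$, the sheaf $\oo_X$ is a simple object of $\A_X$ with $\chi(\oo_X,\oo_X)=3<4$, and it gives the $\PP$-twist of \cite{HT}. Proposition \ref{heart}, Theorem \ref{move} and Lemma \ref{mukai} remain valid in that case.

\begin{prob}
Determine the group of Fourier--Mukai autoequivalences of $D^b(X)$ for a very general fourfold $X$ of $K3^{[2]}$-type.
\end{prob}

On a projective fourfold the heart of Section \ref{perverse} is not available, and the monodromy orbits in a polarised period domain are discrete. So Problem \ref{prob} for double EPW sextics requires a further idea. The same is true in higher dimension, where differentials can connect two inner even columns of the spectral sequence in Lemma \ref{mukai}.

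\begin{prob}
Does Theorem \ref{main} hold for the equivalences of $r$-cyclic type between very general manifolds of $K3^{[n]}$-type with $n\geq3$?
\end{prob}

\end{document}
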